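\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Span}{\operatorname{Span}}
\numberwithin{equation}{section}

\title{Holomorphic immersions between compact ball quotients need not be totally geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be compact manifolds covered by $\B^n$ and $\B^N$, with
$n\ge2$. Cao and Mok proved that every holomorphic immersion $X\to Y$ is
totally geodesic if $N<2n$. We prove that this fails for $n=2$ and every
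$N\ge4$. For a suitable compact $Y$, the lifts $\B^2\to\B^N$ of such
immersions fall into infinitely many equivalence classes under
automorphisms of the two balls. An explicit example with $N=4$ comes from
the Veronese surface in $\PP^4$. This answers the immersion form of a
problem of Siu in the negative, and shows that the Cao--Mok bound is sharp
for surfaces.
\end{abstract}

\section{Introduction}

A holomorphic immersion of small codimension between complex space forms
has little room to bend. Feder \cite{Fe65} proved that a holomorphic
immersion $\PP^n\to\PP^N$ is linear when $N<2n$. This bound is optimal. In
particular, the Veronese surface in $\PP^5$ projects isomorphically into
$\PP^4$, giving a nonlinear embedding of $\PP^2$.

The corresponding question in negative curvature concerns \emph{ball
quotients}, that is, manifolds $\B^n/\Gamma$ with
$\Gamma\subset\operatorname{Aut}(\B^n)$ discrete and torsion-free. Siu
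\cite[p.~182]{Si85} asked whether a holomorphic embedding between compact
ball quotients of dimension at least two must be totally geodesic. The same
question for immersions is known as the \emph{immersion problem}; see
Koziarz--Mok \cite{KM10}. Cao--Mok \cite{CM90} answered it affirmatively
for $N<2n$, and To \cite{To93} extended their theorem to proper immersions
between quotients of finite volume.

The method of Cao--Mok rests on degeneracy of the second fundamental form,
or equivalently of the Gauss map, which Chern classes force when $N<2n$.
For proper maps between balls that are sufficiently smooth up to the
boundary, Hu--Yin--Yuan \cite{HYY26} showed that degeneracy of the Gauss
map characterizes the Veronese maps. The relation between Siu's problem and
the theory of proper maps is discussed by D'Angelo--Xiao \cite{DX17}.

For $N\ge2n$, positive results have required further hypotheses.
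Baldi--Miller--Stover--Ullmo \cite{BMSU24} obtained total geodesy when
sufficiently many closed geodesics are mapped into proper totally geodesic
subvarieties, and they single out $(n,N)=(2,4)$ as the first open case. In
that case Du \cite{Du26} proved total geodesy when the normal bundle is
decomposable. Nonlinear holomorphic maps between ball quotients were
constructed by Mostow \cite{Mo80}, Toledo \cite{Tol03}, Deraux \cite{De11}
and Deroin--March\'e \cite{DM22}, but these maps are not immersions.

In this paper we show that the immersion problem has a negative answer,
already in the first open case. Two holomorphic maps $F,F':\B^n\to\B^N$ are
called \emph{equivalent} if $F'=\beta\circ F\circ\alpha$ for automorphisms
$\alpha$ and $\beta$ of the two balls. The equivalence class of the lift of
a map between ball quotients does not change on passing to finite covers.

\begin{theorem}\label{thm:main}
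For every $N\ge4$ there exist a compact ball quotient $Y$ of dimension $N$,
compact ball quotients $X_1,X_2,\ldots$ of dimension two, and holomorphic
immersions
\[
f_j:X_j\longrightarrow Y,\qquad j\ge1,
\]
such that no $f_j$ is totally geodesic and the lifts $F_j:\B^2\to\B^N$ are
pairwise inequivalent.
\end{theorem}

Together with \cite{CM90}, this settles the immersion problem for surfaces:
total geodesy always holds precisely when $N\le3$. Our second result gives
an independent and more elementary counterexample. It shows that the
Veronese surface marks the limit of the Cao--Mok theorem as it does of
Feder's theorem.

\begin{theorem}\label{thm:veronese}
Let $\ell_1,\ldots,\ell_6$ be the linear forms on $\CC^3$ given by the
inner products with six pairwise non-antipodal vertices of a regular
icosahedron. The map
\[
\Phi:\PP^2\longrightarrow\PP\bigl(\CC^6/\CC(1,\ldots,1)\bigr)=\PP^4,
\qquad [v]\longmapsto[\ell_1(v)^2,\ldots,\ell_6(v)^2],
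\]
induces a holomorphic immersion from a compact ball quotient of dimension
two to a compact ball quotient of dimension four which is not totally
geodesic.
\end{theorem}

The two ball quotients here are finite branched covers of birational models
of $\PP^2/A_5$ and $\PP^4/S_6$, described in Section~\ref{sec:config}. We do
not prove that any of our immersions can be made injective, or that their
lifts are proper. In particular, Siu's question for embeddings between
compact ball quotients is not settled here.

The lattices that we use are known. They come from the work of
Deligne--Mostow \cite{DM86}, Mostow \cite{Mo86} and
Couwenberg--Heckman--Looijenga \cite{CHL05}. The description of
uniformizing maps by flat connections with poles on a reflection
arrangement is taken from \cite{CHL05}. We also use a representation of
Jones \cite{Jo87} at a tenth root of unity. This choice was suggested by
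the work of Deroin--March\'e \cite{DM22}, who found complex hyperbolic
structures from the closely related Fibonacci representations.

The paper is organized as follows. Section~\ref{sec:config} describes the
relevant ball quotients and proves Theorem~\ref{thm:veronese}.
Section~\ref{sec:period} constructs a holomorphic map $G:\B^3\to\B^4$,
equivariant for a homomorphism of cocompact lattices, and locates the
kernel of $dG$ by comparing $G$ with the parametrization of the Segre cubic
by quadrics. Section~\ref{sec:slices} shows that a congruence modulo $2$
produces a dense family of arithmetic two-balls in $\B^3$ which avoid this
kernel. The maps $F_j$ are restrictions of $G$ to these balls.

\section{From configurations of points to compact ball quotients}
\label{sec:config}

\subsection{Preliminaries and the Deligne--Mostow lattices}

All balls carry invariant K\"ahler metrics of the same holomorphic
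sectional curvature. For a holomorphic map $F$ between balls, put
\[
\mu(F):=\inf_{\xi\ne0}\frac{\|dF(\xi)\|}{\|\xi\|},
\]
where $\xi$ ranges over the tangent bundle of the source. This number
depends only on the equivalence class of $F$.

\begin{lemma}\label{lem:mu}
Let $f:X\to Y$ be a holomorphic immersion between compact ball quotients,
with lift $F:\B^n\to\B^N$. Then $\mu(F)>0$. If $f$ is totally geodesic,
then $\mu(F)=1$ and, in real cohomology,
\begin{equation}\label{eq:chern}
\frac{f^*c_1(K_Y)}{N+1}=\frac{c_1(K_X)}{n+1}.
\end{equation}
\end{lemma}

\begin{proof}
Compactness of $X$ gives $\mu(F)>0$, so the metric pulled back by $F$ is
complete. If $f$ is totally geodesic, $F$ is a local biholomorphism into a
totally geodesic $n$-ball. By completeness it is a covering of that ball,
hence a biholomorphism and an isometry. Comparing Ricci forms gives
\eqref{eq:chern}.
\end{proof}

Throughout the paper,
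\[
c=\tfrac3{10},\qquad \zeta=e^{2\pi i/5}=-e^{-2\pi ic},\qquad
\phi=\tfrac{1+\sqrt5}2,\qquad \delta=|1-\zeta|,\qquad \delta^2=3-\phi .
\]
The automorphism $\zeta\mapsto\zeta^2$ of $\mathbb Q(\zeta)$ sends $\phi$
to $-\phi^{-1}$. Call a Hermitian form over $\mathbb Q(\zeta)$
\emph{admissible} if it has signature $(n,1)$ and its image under this
automorphism is positive definite. By Borel--Harish-Chandra \cite{BH62},
the isometries of an admissible form which preserve a given
$\ZZ[\zeta]$-lattice form a cocompact lattice in $U(n,1)$. Different
$\ZZ[\zeta]$-lattices give commensurable groups.

Let $\Br_m$ be the braid group, with generators
$\sigma_1,\ldots,\sigma_{m-1}$ and full twist
$\tau_m=(\sigma_1\cdots\sigma_{m-1})^m$. Let $W_m$ have basis
$e_1,\ldots,e_{m-1}$ and the Hermitian form
\[
\langle e_i,e_i\rangle=\delta^2,\qquad
\langle e_i,e_{i+1}\rangle=1-\zeta,\qquad
\langle e_i,e_j\rangle=0\quad(|i-j|>1).
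\]
The reduced Burau representation on $W_m$ is given by
\[
\sigma_i(w)=w-(1-\zeta)\delta^{-2}\langle w,e_i\rangle e_i .
\]
It preserves the form and the $\ZZ[\zeta]$-span of the $e_i$. The first
five leading principal minors of the Gram matrix are
\begin{equation}\label{eq:minors}
\delta^2,\qquad \delta^2\phi^{-2},\qquad -\delta^4\phi^{-1},\qquad
-2\delta^4\phi^{-1},\qquad -\delta^6\phi^{-1}.
\end{equation}
Thus the form is admissible for $m=4,5,6$. For these $m$, identify
$\B^{m-2}$ with the set of negative lines in $W_m$, and let $\Gamma_m$ be
the image of $\Br_m$ in $\operatorname{Aut}(\B^{m-2})$.

Give the points of $(x_1,\ldots,x_m,x_\infty)\in(\PP^1)^{m+1}$ the weights
$(c,\ldots,c,2-mc)$. Let $Q_m$ be the quotient by $PGL_2(\CC)$ of the set
of configurations in which coincident points always have total weight less
than one. No set of weights has sum one, so $Q_m$ is a projective manifold.
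Write
\[
H_{ij}=\{x_i=x_j\},\qquad E_i=\{x_i=x_\infty\},\qquad
V_m=\CC^m/\CC(1,\ldots,1),
\]
and let $V_m^\circ\subset V_m$ be the set of vectors with distinct
coordinates. Setting $x_\infty=\infty$ gives
$\PP(V_m^\circ)\subset Q_m$. The group $\Br_m$ acts on the universal cover
$\widetilde V_m^\circ$ with quotient $V_m^\circ/S_m$.

The configurations $(\epsilon\xi_1,\ldots,\epsilon\xi_{m-1},1,\infty)$ and
$(\xi_1,\ldots,\xi_{m-1},1/\epsilon,\infty)$ are equivalent. It follows
that $Q_5$ is the blow-up of $\PP(V_5)$ at the five points where four
coordinates agree, with exceptional divisors $E_i$. Likewise, blow up
$\PP(V_6)$ at the six points where five coordinates agree, and remove the
strict transforms of the lines where four coordinates agree. The result is
an open subset $Q_6'$ of $Q_6$.

The following is a special case of \cite{DM86,Mo86}; see also \cite{CHL05},
and \cite{Mc13} for the identification of the monodromy with the Burau
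representation.

\begin{theorem}[Deligne--Mostow, Mostow]\label{thm:DM}
For $m=4,5,6$, the group $\Gamma_m$ is a cocompact lattice and
$\B^{m-2}/\Gamma_m\cong Q_m/S_m$. The natural map $V_m^\circ\to Q_m/S_m$
lifts to a $\Br_m$-equivariant holomorphic submersion
$p:\widetilde V_m^\circ\to\B^{m-2}$. For $m=5,6$, the quotient map
$\B^{m-2}\to Q_m/S_m$ has two branch divisors: the image of the $H_{ij}$,
with index $5$, and the image of the $E_i$, with index $k_m$, where $k_5=5$
and $k_6=2$.
\end{theorem}

The indices are $2/(1-2c)$ and $1/((m-1)c-1)$.

\subsection{Local charts}\label{subsec:charts}

\begin{lemma}\label{lem:unique}
Let $\alpha,\beta:(\CC^n,0)\to(Z,o)$ be finite surjective map germs onto a
normal germ. Suppose that, over each prime divisor of $Z$, all ramification
indices of $\alpha$ and $\beta$ are equal. Then $\alpha$ and $\beta$ differ
by an automorphism of $(\CC^n,0)$.
\end{lemma}

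\begin{proof}
A component of the normalized fiber product is unramified in codimension
one over both copies of $(\CC^n,0)$. By purity of the branch locus, it maps
isomorphically to both.
\end{proof}

Let $x\in Q_5$ or $x\in Q_6'$, and let $K_x\subset S_m$ be generated by the
transpositions $(ij)$ with $x\in H_{ij}$. The germ $(Q_m,x)/K_x$ is smooth,
and its map to $Q_m/S_m$ is unramified in codimension one. In a local
$K_x$-equivariant normalization of the configurations, it has coordinates
of the following kinds:
\begin{enumerate}
\item[(a)] $(x_i-x_j)^2$, for each cluster of exactly two coincident points;
\item[(b)] the coefficients $(a,b)$ of the centered cubic $t^3+at+b$
attached to each cluster of three points;
\item[(c)] an invariant local equation $\epsilon$ of $E_i$, if $x\in E_i$;
\item[(d)] the remaining $K_x$-invariant coordinates of $Q_m$.
\end{enumerate}
Make the substitutions
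\begin{equation}\label{eq:chart}
(x_i-x_j)^2=w^5,\qquad (a,b)=\bigl(I_{20}(w,w'),I_{30}(w,w')\bigr),\qquad
\epsilon=w^{k_m},
\end{equation}
using new variables for each occurrence. Here $I_{12},I_{20},I_{30}$ are
Klein's binary icosahedral forms, scaled so that
$4I_{20}^3+27I_{30}^2=I_{12}^5$. The map $(I_{20},I_{30})$ has degree $600$
and ramifies only along $I_{12}=0$, with index $5$.

By Lemma~\ref{lem:unique}, the new variables, together with those in (d),
are local coordinates on the ball. We call this the \emph{chart} over $x$.
A point at distance $r$ from the origin of the chart corresponds to a
$K_x$-orbit at distance $O(r)$ from $x$.

\subsection{The icosahedral Veronese surface}

Write $\ell_i(v)=a_i\cdot v$, with
\[
\ell_{1,2}=\phi v_3\pm v_2,\qquad \ell_{3,4}=\phi v_2\pm v_1,\qquad
\ell_{5,6}=\phi v_1\pm v_3,
\]
and put $x_i=\ell_i^2$. We have $a_i\cdot a_i=\sqrt5\,\phi$ and
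$a_i\cdot a_j=\pm\phi$ for $i\ne j$. The corresponding Gram matrices show
that any three of the $\ell_i$ are independent and that the six $x_i$ form
a basis of the quadratic forms.

The map $A\mapsto(a_i^TAa_i)_i$ therefore identifies symmetric $3\times3$
matrices with $\CC^6$, and $\Phi$ becomes $[v]\mapsto[vv^T\bmod\CC I]$. The
secant and tangent lines of the Veronese surface consist of matrices of
rank at most two, so they miss $I$. Hence $\Phi$ is an embedding, and its
image spans $\PP^4$.

The rotation group $A_5$ of the icosahedron permutes the $x_i$ doubly
transitively. Each of its $15$ involutions acts on $\PP^2$ as a reflection
in a line, which we call a \emph{mirror}, and on the $x_i$ as a product of
two disjoint transpositions. The mirrors meet in $15$ double points, $10$
triple points and the $6$ quintuple points $[a_i]$. Each mirror contains
two points of each kind. We have
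\begin{equation}\label{eq:differences}
x_1-x_2=4\phi v_2v_3,\qquad x_3-x_4=4\phi v_1v_2,\qquad
x_5-x_6=4\phi v_1v_3 .
\end{equation}
By symmetry, each conic $x_i=x_j$ is the union of the two mirrors whose
reflections interchange $i$ and $j$. It passes simply through $[a_k]$ for
$k\ne i,j$, and it misses $[a_i]$ and $[a_j]$.

Let $S$ be the blow-up of $\PP^2$ at the points $[a_i]$, with exceptional
curves $N_i$. Strict transforms of mirrors will also be called mirrors. The
points $\Phi([a_i])$ are the six points where five coordinates agree, so
$\Phi$ extends to an embedding of the blow-ups, with
\begin{equation}\label{eq:pullback}
\Phi^*E_i=N_i,\qquad \Phi^*H_{ij}=L+L',
\end{equation}
where $L$ and $L'$ are the two mirrors just described. At a point on
exactly one mirror there are thus two coincident pairs. At the double point
$[0:0:1]$ there are three pairs, and at the triple point $[1:1:1]$ there
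are two triples. In particular, $\Phi(S)\subset Q_6'$.

The next lemma is the case of the group $H_3$ with index $5$ in
\cite{CHL05}. We include a short verification.

\begin{lemma}\label{lem:source}
There is a cocompact lattice $\Gamma_S$ with $\B^2/\Gamma_S\cong S/A_5$,
whose branch curves are the image of the mirrors, with index $5$, and the
image of the $N_i$, with index $2$.
\end{lemma}

\begin{proof}
For $s\in S$, let $K_s\subset A_5$ be generated by the reflections whose
mirrors contain $s$. The substitutions \eqref{eq:chart} give smooth charts
over $(S,s)/K_s$ with the required ramification, and so make $S/A_5$ an
orbifold. By Kobayashi--Nakamura--Sakai \cite{KNS89}, a compact orbifold
surface with ample canonical class and $c_1^2=3c_2$ is a quotient of
$\B^2$.

Let $h$ be the class of a line. The orbifold canonical class pulls back to
\begin{equation}\label{eq:KS}
K_S+\tfrac35\sum L+\tfrac12\sum N_i=6h-\tfrac32\sum N_i=\tfrac32(h-K_S).
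\end{equation}
No three of the $[a_i]$ are collinear and the six do not lie on a conic.
Hence $-K_S$ is ample, and so is \eqref{eq:KS}. Its square gives
$60c_1^2=45/2$.

The number $60c_2$ is the sum of the Euler characteristics of the strata of
$S$, each weighted by $|K_s|$ divided by the degree of the chart:
\[
\begin{array}{lcccccc}
\toprule
\text{stratum}&\text{open}&\text{mirrors}&N_i&\text{double}&\text{triple}&L\cap N_i\\
\midrule
\chi&32&-60&-18&15&10&30\\
\text{weight}&1&2/5&1/2&4/25&1/100&1/5\\
\bottomrule
\end{array}
\]
The sum is $15/2$, so $c_1^2=3c_2$.
\end{proof}

\begin{lemma}\label{lem:locallift}
Near every point, the composition $\B^2\to S/A_5\to Q_6/S_6$ lifts to a
holomorphic immersion into $\B^4$.
\end{lemma}

\begin{proof}
Let $s\in S$ and $x=\Phi(s)$. Since $K_s\subset K_x$, there is an induced
map $(S,s)/K_s\to(Q_6,x)/K_x$.

Suppose first that $s$ is a triple point, say $[1:1:1]$. The clusters are
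$\{1,3,5\}$ and $\{2,4,6\}$, and $(Q_6,x)\cong(V_3,0)\times(V_3,0)$. Within
either cluster, $x_i-x_j$ is a unit times $\ell_i-\ell_j$. Since the three
forms are independent, both projections $(S,s)\to(V_3,0)$ are
$S_3$-equivariant isomorphisms. By Lemma~\ref{lem:unique}, both lift to
isomorphisms of charts. Together they give the required immersion.

At any other point, the mirrors and exceptional curves have normal
crossings. Choose coordinates $(y_1,y_2)$ in which $K_s$ acts by sign
changes and these curves are coordinate axes. The chart over $s$ is given
by $y_k^2=z_k^5$ if $\{y_k=0\}$ is a mirror, by $y_k=z_k^2$ if it is an
exceptional curve, and by $y_k=z_k$ otherwise. By \eqref{eq:pullback}, each
coordinate of type (a) pulls back to a unit times the fifth power of a
monomial in $z$. A coordinate of type (c) pulls back to a unit times
$z_k^2$. Extracting roots gives a holomorphic lift $F$.

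If $\{y_k=0\}$ is a mirror or an exceptional curve, some component of $F$
is a unit times $z_k$. This follows from \eqref{eq:differences} at a double
point and from \eqref{eq:pullback} elsewhere. Thus $\ker dF_0$ lies in the
subspace $Z$ on which all such $z_k$ vanish. On $Z$ we have $y=z$. Since
$\Phi$ is an immersion, the distance estimate of
Section~\ref{subsec:charts} gives $|z|=O(|F(z)|)$ on $Z$. Hence
$\ker dF_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:veronese}]
The irreducible surface $\Phi(\PP^2)$ spans $\PP^4$, so its general point
has trivial stabilizer in $S_6$. By the identity theorem, $\Gamma_6$
therefore permutes the germs of lifts at each point of $\B^2$ simply
transitively. These germs form a covering space of $\B^2$. A section of it
is a holomorphic immersion $F:\B^2\to\B^4$, equivariant for a homomorphism
$\Gamma_S\to\Gamma_6$. Choose a torsion-free subgroup of finite index in
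$\Gamma_6$, and then one in its preimage in $\Gamma_S$. We obtain an
immersion $f:X\to Y$ of compact ball quotients.

The classes $K_X$ and $K_Y$ are pulled back from the two orbifold canonical
classes. Evaluate these on a general line of $\PP^2$. By \eqref{eq:KS}, the
first has degree $6$. The second is represented on $Q_6$ by
$K_{Q_6}+\frac35\sum H_{ij}+\frac12\sum E_i$. The image of the line is a
conic disjoint from the $E_i$, so the degree is
$2(-5+15\cdot\frac35)=8$. Since $8/5\ne6/3$, identity \eqref{eq:chern}
fails on the corresponding curves in $X$. Hence $f$ is not totally
geodesic.
\end{proof}

\section{The Jones representation, its period map, and the kernel}
\label{sec:period}

From now on, put $\Gamma=\Gamma_5$ and $V=V_5$. In
$\B^3\subset\PP(W_5)$, consider the two-ball and the disc
\[
D:=\B^3\cap\PP\bigl(\Span\{e_1,e_2,e_3\}\bigr),\qquad
C:=\B^3\cap\PP\bigl(\{e_1,e_2\}^\perp\bigr).
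\]
The twist $\tau_4$ acts by $\zeta^{-1}$ on $W_4=\Span\{e_1,e_2,e_3\}$ and
trivially on the positive line $W_4^\perp$. Its fixed set in $\B^3$ is
therefore $D$. Since $\tau_4$ is a meridian of $E_5$, every point of $\B^3$
over some $E_i$ belongs to $\Gamma D$. Similarly, a point over a
configuration with three coincident points is fixed by a conjugate of
$\langle\sigma_1,\sigma_2\rangle$, and so belongs to $\Gamma C$.

The orbifold fundamental group of $\PP(V^\circ)/S_5$ is
$\Br_5/\langle\tau_5\rangle$. The fundamental group of the complement of
the ramification divisor in $\B^3$ is generated by meridians. Hence
Theorem~\ref{thm:DM} gives
\begin{equation}\label{eq:presentation}
\Gamma=\Br_5/\langle\!\langle\tau_5,\ \sigma_1^5,\ \tau_4^5\rangle\!\rangle .
\end{equation}

\subsection{The Jones representation and an equivariant map}

Let $\mathcal H_m$ be the quotient of $\CC[\Br_m]$ by the relations
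$(\sigma_i-1)(\sigma_i-\zeta)=0$. Its Hecke parameter $-\zeta$ has order
$10$, so $\mathcal H_m$ is semisimple for $m\le5$. Its simple modules
deform those of $S_m$ and obey the same branching rule. The module $W_m$
corresponds to the partition $(m-1,1)$. Let $J$ be the five-dimensional
module corresponding to $(3,2)$; see \cite{Jo87}.

\begin{lemma}\label{lem:jones}
In a suitable basis of $J$, the group $\Br_5$ acts by matrices over
$\ZZ[\zeta]$ and preserves an admissible form $h_J$ of signature $(4,1)$.
The $\zeta$-eigenspace of $\sigma_1$ is positive definite.
\end{lemma}

\begin{proof}
Use the Temperley--Lieb model of $J$. A basis consists of the noncrossing
matchings of six points,
\begin{gather*}
b_1=\{12,34,56\},\qquad b_2=\{23,45,16\},\\
b_3=\{14,23,56\},\qquad b_4=\{25,34,16\},\qquad b_5=\{36,45,12\}.
\end{gather*}
The operator $t_i$ multiplies a matching by $\delta$ if it pairs $i$ with
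$i+1$. Otherwise it pairs $i$ with $i+1$ and pairs their former partners
with each other. The action is $\sigma_i=1+\lambda t_i$ for $1\le i\le4$,
where $\lambda=(\zeta-1)/\delta$. Note that $\lambda^2=-\zeta$.

Set $h_J(b_i,b_j)=\delta^{k-1}$, where $k$ is the number of loops in
$b_i\cup b_j$. The $t_i$ are self-adjoint, so the $\sigma_i$ are
isometries. The Gram matrix is
\[
\begin{pmatrix}
\delta^2&1&\delta&\delta&\delta\\
1&\delta^2&\delta&\delta&\delta\\
\delta&\delta&\delta^2&1&1\\
\delta&\delta&1&\delta^2&1\\
\delta&\delta&1&1&\delta^2
\end{pmatrix}.
\]
It has the eigenvalue $\delta^2-1$ three times. The other two eigenvalues
have positive sum and product $(\delta^2-1)(\delta^2-2)$. Since
$1<\delta^2<2$, the signature is $(4,1)$. The $\zeta$-eigenspace of
$\sigma_1$ is $\Span\{b_1,b_5\}$, which is positive definite.

When $t_i$ changes a matching, it moves it between $\{b_1,b_2\}$ and
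$\{b_3,b_4,b_5\}$. Hence, in the basis
$b_1,b_2,\lambda b_3,\lambda b_4,\lambda b_5$, both the $\sigma_i$ and
$h_J$ have entries in $\ZZ[\zeta]$. Replacing $\zeta$ by $\zeta^2$ replaces
$\delta^2$ by $2+\phi>2$, and the form becomes positive definite.
\end{proof}

Identify $\B^4$ with the set of negative lines in $J$. As a module over
$\mathcal H_4$,
\begin{equation}\label{eq:branching}
J\cong W_4\oplus J',
\end{equation}
where $J'$ corresponds to $(2,2)$. On a simple module, the full twist acts
by $e^{-2\pi ic\nu}$, where $\nu$ is the scalar by which
$\sum_{i<j}(1-(ij))$ acts on the corresponding representation of the
symmetric group. Here $\nu=4$ for $W_4$ and $\nu=6$ for $J'$, so $\tau_4$
acts on the two summands by $\zeta^{-1}$ and $\zeta$. Thus $\sigma_1^5$ and
$\tau_4^5$ act trivially on $J$, while $\tau_5$ is scalar. By
\eqref{eq:presentation}, we obtain a homomorphism
\[
\rho:\Gamma\longrightarrow\operatorname{Aut}(\B^4).
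\]

The decomposition \eqref{eq:branching} is orthogonal. By Schur's lemma,
$h_J$ restricts on $W_4$ to a nonzero real multiple of
$\langle\,,\rangle$. The multiple is positive because $h_J$ has negative
index one. Hence the fixed set $D'$ of $\rho(\tau_4)$ in $\B^4$ is the ball
of this summand, and we have a $\Br_4$-equivariant biholomorphism
$\iota:D\to D'$.

We use the following results on harmonic maps. Let $M$ be a compact
K\"ahler manifold, and let $\pi_1(M)\to\operatorname{Aut}(\B^N)$ have
reductive Zariski closure. Then there is an equivariant harmonic map
$\widetilde M\to\B^N$ (Corlette \cite{Co88}). It is unique if the image
group preserves no point and no geodesic (Hartman \cite{Ha67}). If its real
rank is at least four somewhere, it is holomorphic or antiholomorphic (Siu
\cite{Si80}; see \cite{Co88} for the equivariant setting).

\begin{proposition}\label{prop:G}
There is a $\rho$-equivariant holomorphic map $G:\B^3\to\B^4$ with
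$G|_D=\iota$.
\end{proposition}

\begin{proof}
Let $\Gamma_0\subset\Gamma$ be a torsion-free normal subgroup of finite
index. Since $J$ is irreducible, $\rho(\Gamma_0)$ has reductive Zariski
closure. It contains a subgroup acting cocompactly on $D'$, by the case
$m=4$ of Theorem~\ref{thm:DM}, so it preserves no point or geodesic. Hence
there is a unique $\Gamma_0$-equivariant harmonic map $G$. Uniqueness makes
it $\Gamma$-equivariant.

Equivariance under $\tau_4$ gives $G(D)\subset D'$. The map
$\iota^{-1}\circ G|_D$ commutes with $\Gamma_4$. On a compact manifold
quotient of $D$ it is homotopic to the identity along geodesics, so it has
degree one and has real rank four somewhere. By Siu's theorem, $G$ is
holomorphic or antiholomorphic. In either case $\iota^{-1}\circ G|_D$ is
harmonic, and uniqueness shows that it is the identity. Therefore
$G|_D=\iota$, and $G$ is holomorphic.
\end{proof}

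\subsection{Comparison with the Segre cubic}

The quadrics $(x_i-x_j)(x_k-x_l)$ on $V$, with $i,j,k,l$ distinct, span the
irreducible representation $(3,2)$ of $S_5$. Let $U$ be the dual of this
span, and let
\[
q:V\longrightarrow U
\]
be the evaluation map. Its projectivization parametrizes the Segre cubic.
Since $V\otimes V\cong\CC\oplus V\oplus U\oplus\Lambda^2V$, every
equivariant bilinear map $V\times V\to U$ is a multiple of
$(x,\xi)\mapsto dq_x(\xi)$. In particular, every equivariant polynomial map
$V\to U$ of degree at most two is a multiple of $q$.

Let $s_{ij}$ denote the transposition $(ij)$, acting on $V$ or $U$, and put
\[
\Omega:=\sum_{i<j}(1-s_{ij})\,\frac{d(x_i-x_j)}{x_i-x_j}.
\]
The sum $\sum_{i<j}(1-s_{ij})$ acts by $5$ on $V$ and by $8$ on $U$. The
Knizhnik--Zamolodchikov connection $d-c\,\Omega$ is flat and
$S_5$-equivariant. Its monodromy factors through $\mathcal H_5$ and, since
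$\mathcal H_5$ is semisimple, is the simple module with the same partition
\cite{GGOR03}. Consequently there are invertible solutions
\[
\Theta(x):W_5\to V,\qquad \Psi(x):J\to U,\qquad x\in\widetilde V^\circ,
\]
of $d\Theta=c\,\Omega\Theta$ and $d\Psi=c\,\Omega\Psi$ such that
\[
\Theta(\beta x)\beta=\overline\beta\,\Theta(x),\qquad
\Psi(\beta x)\beta=\overline\beta\,\Psi(x)
\]
for every $\beta\in\Br_5$ with image $\overline\beta\in S_5$. They are
homogeneous of degrees $5c$ and $8c$. Define
\[
\widehat p(x):=\Theta(x)^{-1}x,\qquad \widehat G(x):=\Psi(x)^{-1}q(x).
\]

If $x_0\in V$ has no four equal coordinates, the \emph{chart over $x_0$}
will mean the product of the chart over $[x_0]\in Q_5$ with a radial
coordinate given by a $K_{x_0}$-invariant linear form.

\begin{lemma}\label{lem:formula}
We have $p=[\widehat p\,]$ and $G\circ p=[\widehat G]$. If $x_0\in V$ has
no four equal coordinates, each branch of $\widehat p$ and $\widehat G$
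extends to a nowhere vanishing holomorphic map on the chart over $x_0$.
\end{lemma}

\begin{proof}
We give the proof for $G$. The map $x\mapsto\Psi(x)G(p(x))$ descends to an
$S_5$-equivariant holomorphic map $\PP(V^\circ)\to\PP(U)$. We first extend
it across a general point $x_0$ of a hyperplane $y:=x_i-x_j=0$.

Put $s=s_{ij}$, and let $U=U_+\oplus U_-$ be its eigenspace decomposition.
The residue $c(1-s)$ has eigenvalues $0$ and $3/5$, whose difference is not
an integer. Hence each local branch of $\Psi$ has the form
\[
\Psi=A(x)\,y^{c(1-s)}M,
\]
where $M:J\to U$ is constant and $A$ is holomorphic with $A(x_0)=I$. Such
an $A$ is unique, so $A(sx)=sA(x)s$. Under $M$, the local half twist
$\sigma$ acts by $1$ on $U_+$ and by $\zeta$ on $U_-$.

In the chart, $\sigma$ acts by $w\mapsto\zeta w$, where $w=y^{2/5}$. The
value of $G$ at the center is a negative eigenline of $\sigma$. By
Lemma~\ref{lem:jones}, its eigenvalue is $1$. Normalizing by a
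$\sigma$-invariant linear form, we obtain a nowhere vanishing local lift
$g$ of $G$ to $J$ with $g\circ\sigma=\sigma g$. Expanding in $w$ gives
$Mg=g_++wg_-$, where $g_\pm$ takes values in $U_\pm$ and is holomorphic in
$w^5=y^2$ and the other variables. Therefore
\begin{equation}\label{eq:local}
\Psi g=A(x)(g_++y\,g_-).
\end{equation}
This is holomorphic in $x$, and its value at $x_0$ is a nonzero vector of
$U_+$.

Our map to $\PP(U)$ thus extends outside a set of codimension two, and so
it is rational. Represent it by a homogeneous polynomial map $P:V\to U$ of
degree $d$ whose components have no common factor. Then $P$ is equivariant
up to a character of $S_5$. This character is trivial, because
$0\ne P(x_0)\in U_+$.

By \eqref{eq:local}, the lift $\Psi^{-1}P$ of $G\circ p$ is a unit multiple
of $g$ near $x_0$. The function
\[
u:=-\log\bigl(-h_J(\Psi^{-1}P,\Psi^{-1}P)\bigr)
\]
is single-valued and plurisubharmonic on $V^\circ$, and it is locally
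bounded near general points of the hyperplanes. It therefore extends
plurisubharmonically across these points, and then across the remaining set
of codimension two. In particular, it is bounded above near $0\in V$. Since
\[
u(tx)=u(x)+2(8c-d)\log|t|,
\]
we obtain $d\le8c=12/5$. Thus $P$ is a nonzero multiple of $q$, and
$G\circ p=[\widehat G]$.

On any chart, $\widehat G$ is now a scalar multiple of a nowhere vanishing
holomorphic lift of $G$. The scalar factor is locally holomorphic and
nonzero outside a set of codimension two. It is therefore single-valued and
extends to a unit.

The same argument applies to the identity map of $\B^3$, with $\Theta$ in
place of $\Psi$, because the $\zeta$-eigenvector $e_1$ is positive. It
gives a nonzero equivariant polynomial map $V\to V$ of degree at most
$5c=3/2$, which is a multiple of the identity.
\end{proof}

\subsection{The kernel of the differential}

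\begin{lemma}\label{lem:rank}
Suppose that $x_0\in V$ has no four equal coordinates, and let $z\in\B^3$
lie over $[x_0]$. Then $\dim\ker dG_z=\dim\ker dq_{x_0}$.
\end{lemma}

\begin{proof}
The difference $(1-s_{ij})q(x)=q(x)-q(s_{ij}x)$ is divisible by $x_i-x_j$.
Hence $\Omega_x(\xi)q(x)$ is bilinear in $(x,\xi)$. It is equivariant, so
it is a multiple of $dq_x(\xi)$, and taking $\xi=x$ shows that the multiple
is $4$. Also $\Omega_x(\xi)x=5\xi$. Consequently
\begin{equation}\label{eq:derivatives}
d\widehat G=(1-4c)\Psi^{-1}dq,\qquad d\widehat p=(1-5c)\Theta^{-1}dx .
\end{equation}
Both constants are nonzero.

By equivariance, we may work with any branch on the chart over $x_0$. There
$\widehat p$ is homogeneous of nonzero degree and its projectivization is a
submersion, so $\widehat p$ is a local biholomorphism. Thus
\[
T:=d\widehat G\circ(d\widehat p)^{-1}:W_5\longrightarrow J
\]
is holomorphic on the chart. Let $T_0$ be its value at the center. Since
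$\widehat G$ is nowhere zero and homogeneous of nonzero degree, Euler's
identity gives $\ker dG_z\cong\ker T_0$. Away from the hyperplanes,
\eqref{eq:derivatives} gives $T=\frac25\Psi^{-1}\,dq\,\Theta$.

Approach $x_0$ along $x_0+t\xi$, where $\xi\in V^\circ$ and
$t\downarrow0$. The restricted connection has residue
$c\sum(1-s_{ij})$, the sum being over the transpositions that fix $x_0$.
Denote this operator by $R_V$ on $V$ and by $R_U$ on $U$. These
transpositions generate one of the groups
$1$, $S_2$, $S_2\times S_2$, $S_3$, $S_3\times S_2$. Hence the residues are
diagonalizable, with eigenvalues in $\{0,c,\ldots,8c\}$. No two of these
numbers differ by a nonzero integer. Up to constant invertible factors on
the right, we therefore have
\[
\Psi=A(t)t^{R_U},\qquad \Theta=B(t)t^{R_V},\qquad A(0)=I,\quad B(0)=I,
\]
with $A$ and $B$ holomorphic. Up to constant invertible factors, $T_0$ is
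thus the limit of
\[
t^{-R_U}N(t)\,t^{R_V},\qquad N(t):=A(t)^{-1}dq_{x_0+t\xi}\,B(t).
\]

The block from the $\beta$-eigenspace of $R_V$ to the $\alpha$-eigenspace
of $R_U$ is $t^{\beta-\alpha}N_{\alpha\beta}(t)$. If $\alpha\ne\beta$, the
exponent is not an integer, so the limit, being finite, is zero. If
$\alpha=\beta$, the limit is the corresponding block of $dq_{x_0}$.
Finally, $dq_{x_0}$ intertwines $R_V$ and $R_U$, so its other blocks
vanish. The limit is therefore $dq_{x_0}$.
\end{proof}

\begin{lemma}\label{lem:segre}
If $x\in V$ has no three equal coordinates, then $\ker dq_x=0$. If it has
three but not four equal coordinates, then $\dim\ker dq_x=1$.
\end{lemma}

\begin{proof}
The condition $dq_x(\xi)=0$ says that
\begin{equation}\label{eq:kernel}
(x_i-x_j)(\xi_k-\xi_l)+(\xi_i-\xi_j)(x_k-x_l)=0
\end{equation}
for all distinct $i,j,k,l$. Suppose that no three coordinates are equal. If
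$x_i=x_j$, we can choose $k,l$ with $x_k\ne x_l$, and so $\xi_i=\xi_j$. For
the other pairs, put $r_{ij}=(\xi_i-\xi_j)/(x_i-x_j)$. Then
$r_{ij}=-r_{kl}$ for disjoint pairs.

The graph on the ten pairs, with disjoint pairs adjacent, is the Petersen
graph. We have deleted at most one vertex or two adjacent vertices. The
remaining graph is connected and contains a cycle of length five. Hence all
$r_{ij}$ vanish, and $\xi=0$ in $V$.

In the second case, normalize $x=(0,0,0,x_4,x_5)$ with $x_4x_5\ne0$.
Equation \eqref{eq:kernel} gives $\xi_1=\xi_2=\xi_3$, and we may take this
common value to be zero. The only remaining condition is
$x_4\xi_5+x_5\xi_4=0$.
\end{proof}

\begin{proposition}[Kernel of the period map]\label{prop:kernel}
The map $G$ is not an immersion. Every nonzero tangent vector annihilated
by $dG$ is, up to the action of $\Gamma$, either normal to $D$ at a point
of $D$, or tangent to $C$ at a point of $C$.
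\end{proposition}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:rank}
and~\ref{lem:segre}. For the second, note that $\ker dG_z$ is invariant
under the stabilizer of $z$ in $\Gamma$.

If $z\in D$, the kernel is invariant under the complex reflection $\tau_4$,
and it meets $T_zD$ trivially by Proposition~\ref{prop:G}. It is therefore
contained in the normal line.

If $z\notin\Gamma D$, Lemma~\ref{lem:rank} applies. By
Lemma~\ref{lem:segre}, a nonzero kernel is a line, and after a translation
by $\Gamma$ we have $z\in C$. The group $\langle\sigma_1,\sigma_2\rangle$
acts trivially on $T_zC$ and irreducibly on the two-dimensional normal
space $\Span\{e_1,e_2\}$. Its only invariant line is $T_zC$.
\end{proof}

\section{Arithmetic slices and the construction of the immersions}
\label{sec:slices}

For a positive vector $v\in W_5$, let
\[
\B_v:=\B^3\cap\PP(v^\perp).
\]
This is a totally geodesic two-ball. We need vectors $v$ for which $\B_v$
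has a cocompact stabilizer and avoids all the directions in
Proposition~\ref{prop:kernel}. The factor $2$ in the fourth minor in
\eqref{eq:minors} makes this possible.

\subsection{A congruence condition}

Let $\mathcal L\subset W_5$ be the $\ZZ[\zeta]$-span of $e_1,\ldots,e_4$,
and put
\[
\Sigma:=\bigl\{v\in\mathcal L\setminus2\mathcal L:\
\langle v,\mathcal L\rangle\subset2\ZZ[\zeta]\bigr\}.
\]

\begin{lemma}\label{lem:sigma}
The set $\Sigma$ is invariant under $\Br_5$, dense in $W_5$, and disjoint
from $\Span\{e_1,e_2,e_3\}$.
\end{lemma}

\begin{proof}
Invariance follows from the definition. The quotient
$\ZZ[\zeta]/2\ZZ[\zeta]$ is the field $\mathbb F_{16}$, in which $\delta^2$
and $\phi$ are nonzero. By \eqref{eq:minors}, the induced form on
$\mathcal L/2\mathcal L$ is degenerate, while its restriction to the span
of $e_1,e_2,e_3$ is nondegenerate. Its radical is thus a line outside this
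span.

The set $\Sigma$ consists of the lifts of the nonzero vectors of this line.
Hence it is nonempty, and each of its elements has nonzero
$e_4$-coefficient. It is also invariant under translation by
$2\mathcal L$, which is dense in $W_5$ because $\ZZ[\zeta]$ is dense in
$\CC$.
\end{proof}

\begin{proposition}\label{prop:slice}
If $v\in\Sigma$ is positive, then $G|_{\B_v}$ is an immersion, and the
stabilizer of $\B_v$ in $\Gamma$ acts cocompactly on $\B_v$.
\end{proposition}

\begin{proof}
Suppose that $dG$ annihilates a nonzero tangent vector $\xi$ of $\B_v$.
Since $\Sigma$ is invariant, Proposition~\ref{prop:kernel} allows us to
assume that $\xi$ is normal to $D$ or tangent to $C$. The projective line
tangent to $\xi$ lies in $\PP(v^\perp)$. In the first case, this line
contains the point $\PP(W_4^\perp)$, so $v\in\Span\{e_1,e_2,e_3\}$. In the
second case, it is $\PP(\{e_1,e_2\}^\perp)$, so $v\in\Span\{e_1,e_2\}$.
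Both conclusions contradict Lemma~\ref{lem:sigma}.

The form on $W_5$ is admissible, so the isometry group of $\mathcal L$ is
discrete. Its image in $\operatorname{Aut}(\B^3)$ contains the lattice
$\Gamma$, necessarily with finite index. This isometry group is
commensurable with that of $(\mathcal L\cap v^\perp)\oplus\ZZ[\zeta]v$. The
form on $v^\perp$ is admissible of signature $(2,1)$, so the isometry group
of $\mathcal L\cap v^\perp$ acts cocompactly on $\B_v$. The second
assertion follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:kernel}, there is a unit tangent vector $\xi_0$ of
$\B^3$ with $dG(\xi_0)=0$. Choose a positive vector $v_0\in W_5$ such that
$\xi_0$ is tangent to $\B_{v_0}$. By Lemma~\ref{lem:sigma}, there are
positive vectors $v_j\in\Sigma$ with $v_j\to v_0$.

The orthogonal sum of $h_J$ and the standard positive form on $\CC^{N-4}$
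is admissible. Let $\Lambda$ be a torsion-free subgroup of finite index in
its group of isometries over $\ZZ[\zeta]$. Then $Y:=\B^N/\Lambda$ is a
compact ball quotient. Let $F_j$ be the composition of $G|_{\B_{v_j}}$ with
the totally geodesic inclusion $\B^4\subset\B^N$. By
Proposition~\ref{prop:slice}, $F_j$ is a holomorphic immersion.

The elements of $\Lambda$ that act trivially on $\CC^{N-4}$ form a subgroup
$\Lambda'$ of finite index in the group of isometries of $h_J$ over
$\ZZ[\zeta]$. By Lemma~\ref{lem:jones}, there is a torsion-free subgroup
$\Gamma'\subset\Gamma$ of finite index which $\rho$ maps into the image of
$\Lambda'$ in $\operatorname{Aut}(\B^4)$. Let $X_j$ be the quotient of
$\B_{v_j}$ by its stabilizer in $\Gamma'$. By
Proposition~\ref{prop:slice}, $X_j$ is a compact ball quotient of dimension
two. By equivariance, $F_j$ descends to a holomorphic immersion
$f_j:X_j\to Y$.

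Lemma~\ref{lem:mu} gives $\mu(F_j)>0$. On the other hand, the balls
$\B_{v_j}$ have unit tangent vectors converging to $\xi_0$, so
$\mu(F_j)\to0$. After passing to a subsequence, we have
\[
1>\mu(F_1)>\mu(F_2)>\cdots>0 .
\]
Since $\mu$ is an invariant of equivalence, the $F_j$ are pairwise
inequivalent. By Lemma~\ref{lem:mu}, no $f_j$ is totally geodesic.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BMSU24} G. Baldi, N. Miller, M. Stover and E. Ullmo,
\emph{Rich representations and superrigidity}, arXiv:2402.03601.

\bibitem{BH62} A. Borel and Harish-Chandra, \emph{Arithmetic subgroups of
algebraic groups}, Ann. of Math. 75 (1962).

\bibitem{CM90} H.-D. Cao and N. Mok, \emph{Holomorphic immersions between
compact hyperbolic space forms}, Invent. Math. 100 (1990).

\bibitem{Co88} K. Corlette, \emph{Flat $G$-bundles with canonical metrics},
J. Differential Geom. 28 (1988).

\bibitem{CHL05} W. Couwenberg, G. Heckman and E. Looijenga, \emph{Geometric
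structures on the complement of a projective arrangement}, Publ. Math.
IH\'ES 101 (2005).

\bibitem{DX17} J. P. D'Angelo and M. Xiao, \emph{Symmetries and regularity
for holomorphic maps between balls}, arXiv:1711.06539.

\bibitem{DM86} P. Deligne and G. D. Mostow, \emph{Monodromy of
hypergeometric functions and non-lattice integral monodromy}, Publ. Math.
IH\'ES 63 (1986).

\bibitem{De11} M. Deraux, \emph{Forgetful maps between Deligne--Mostow ball
quotients}, Geom. Dedicata 150 (2011).

\bibitem{DM22} B. Deroin and J. March\'e, \emph{Toledo invariants of
topological quantum field theories}, preprint, 2022.

\bibitem{Du26} R. Du, \emph{Split normal bundles and rigidity of holomorphic
immersions from compact ball quotients}, arXiv:2610.24374.

\bibitem{Fe65} S. Feder, \emph{Immersions and embeddings in complex
projective spaces}, Topology 4 (1965).

\bibitem{GGOR03} V. Ginzburg, N. Guay, E. Opdam and R. Rouquier, \emph{On
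the category $\mathcal O$ for rational Cherednik algebras}, Invent. Math.
154 (2003).

\bibitem{Ha67} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J.
Math. 19 (1967).

\bibitem{HYY26} T. Hu, W. Yin and P. Yuan, \emph{Rigidity for proper
holomorphic ball maps with degenerate CR Gauss map}, arXiv:2610.06219.

\bibitem{Jo87} V. F. R. Jones, \emph{Hecke algebra representations of braid
groups and link polynomials}, Ann. of Math. 126 (1987).

\bibitem{KNS89} R. Kobayashi, S. Nakamura and F. Sakai, \emph{A numerical
characterization of ball quotients for normal surfaces with branch loci},
Proc. Japan Acad. Ser. A 65 (1989).

\bibitem{KM10} V. Koziarz and N. Mok, \emph{Nonexistence of holomorphic
submersions between complex unit balls equivariant with respect to a lattice
and their generalizations}, arXiv:0804.2122.

\bibitem{Mc13} C. T. McMullen, \emph{Braid groups and Hodge theory}, Math.
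Ann. 355 (2013).

\bibitem{Mo80} G. D. Mostow, \emph{On a remarkable class of polyhedra in
complex hyperbolic space}, Pacific J. Math. 86 (1980).

\bibitem{Mo86} G. D. Mostow, \emph{Generalized Picard lattices arising from
half-integral conditions}, Publ. Math. IH\'ES 63 (1986).

\bibitem{Si80} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and
the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem{Si85} Y.-T. Siu, \emph{Some recent results in complex manifold
theory related to vanishing theorems for the semipositive case},
Arbeitstagung Bonn 1984, Lecture Notes in Math. 1111, Springer, 1985.

\bibitem{To93} W.-K. To, \emph{Total geodesy of proper holomorphic
immersions between complex hyperbolic space forms of finite volume}, Math.
Ann. 297 (1993).

\bibitem{Tol03} D. Toledo, \emph{Maps between complex hyperbolic surfaces},
Geom. Dedicata 97 (2003).

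\end{thebibliography}

\end{document}
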